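\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\teps}{\widetilde\varepsilon}
\newcommand{\res}{\mathsf r}
\newcommand{\jmp}{\mathsf j}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\Cdata}{C_{\rm data}}
\newcommand{\Cerr}{C_{\rm err}}
\newcommand{\Cwork}{C_{\rm work}}
\newcommand{\step}[1]{\par\smallskip{\bf Step~#1.}\quad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tree}{tree}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diver}{div}
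\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{algorithm}[lemma]{Algorithm}

\title{Instance optimal $hp$-adaptive FEM\\with almost linear computational cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $hp$-adaptivity for diffusion problems on polygons can be realized at almost linear cost. Our algorithm halves its error bound in each step and returns instance optimal $hp$-partitions. One step needs $N^{1+o(1)}$ arithmetic operations, where $N$ is the size of the smallest $hp$-partition which resolves solution and data to comparable accuracy. The bound includes coarsening and the iterative solution of all linear systems. It is uniform in the polynomial degrees and in the accuracy, and it requires neither regularity nor a saturation assumption.
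\end{abstract}
\maketitle

\section{Introduction}

For a fixed polynomial degree, the complexity of adaptive finite element methods (AFEM) is well understood. Optimal rates are known with respect to the number of unknowns~\cite{bdd,ckns,axioms}. With inexact solvers and nested iteration, they also hold with respect to the computational work~\cite{stevenson,ghps18,ghps21,bfmps}. The constants in these results depend on the degree.

Much less is known if the degrees are chosen adaptively, too. Canuto, Nochetto, Stevenson, and Verani~\cite{cnsv1} alternate error reduction with the near-best $hp$-approximation algorithm of Binev~\cite{binev}. They prove that the coarsened partitions are instance optimal in one and two dimensions. The cost of such a method has remained open. In~\cite[Section~1]{cnsv2}, the same authors name a cost proportional to the dimension $N$ as the ideal, and they note that their earlier analysis only yields a bound which is exponential in $N$. Their remedy rests on a saturation property with numerical evidence, and on the assumption that linear systems are solved in linear time. The recent works~\cite{dv,cdgv} obtain degree-robust contraction under a criterion which is checked {\sl a~posteriori}. The multigrid method of~\cite{imps} contracts uniformly in the degree, but its patch solves have superlinear cost in the local dimension. The fast solver of~\cite{kop} is restricted to tensor-product meshes. Finally, the algorithm of~\cite{binev} may itself need of the order of $N^2$ local error evaluations.

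The present work settles the question in two dimensions up to a factor $N^{o(1)}$. Let $\Omega\subset\R^2$ be a bounded polygonal Lipschitz domain, $f\in L^2(\Omega)$, and $g\in L^2(\Omega)^2$. Let $A\in L^\infty(\Omega)^{2\times2}$ be symmetric with eigenvalues in $[\alpha,\beta]$, where $\alpha>0$. We seek $u\in H^1_0(\Omega)$ with
\begin{align}\label{eq:pde}
 (A\nabla u,\nabla v)=(f,v)+(g,\nabla v)\quad\text{for all }v\in H^1_0(\Omega).
\end{align}
Let $N(\eps)$ be the minimal size of an $hp$-partition which resolves $u$ and the data up to $\eps$. For $\eps_\ell:=2^{-\ell}$ and a fixed $\delta>0$, our algorithm computes $hp$-partitions $\DD_\ell$ of size $|\DD_\ell|$ and piecewise polynomials $u_\ell$ such that
\begin{align}\label{eq:intro}
 \norm{u-u_\ell}{H^1(\DD_\ell)}\lesssim\eps_\ell,\qquad
 |\DD_\ell|\lesssim N(\delta\eps_\ell),\qquad
 \text{work of step }\ell\le N(\delta\eps_\ell)^{1+o(1)}.
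\end{align}
As for the near-best partitions of~\cite{cnsv1}, hanging nodes and arbitrary jumps of the degree are admitted, and the error is measured in the broken $H^1$-norm. The work is counted in exact arithmetic, and the data are accessed through their local polynomial approximations.

The alternation of coarsening and error reduction is taken from~\cite{bdd,cnsv1}, but both routines are different. The main obstacle is that $\eps_\ell$ can be exponentially small in $N$. We must therefore move polynomials of high degree to many small triangles with an accuracy that is unrelated to $N$. Done exactly, this is a bivariate multipoint evaluation, for which we only know of superlinear arithmetic bounds; see~\cite{nssv}. Our key observation is that a polynomial which is close to a cheap piecewise polynomial has small effective degrees on the whole bisection tree between the two. After this compression, all remaining quantities exceed the current error at most by a power of $N$. They can be treated by low-order methods, in the spirit of low-order preconditioning~\cite{orszag,bccd}.

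\medskip
{\bf Outline of work.}\quad Section~\ref{sec:discretization} defines $N(\eps)$ and the cost model. Section~\ref{sec:polynomials} studies polynomials on bisection trees and contains the key estimate (Proposition~\ref{prop:key}). Section~\ref{sec:coarsening} gives a near-best coarsening routine of almost linear cost (Proposition~\ref{prop:coarsen}). Section~\ref{sec:reduction} reduces the error at almost linear cost (Proposition~\ref{prop:reduce}). Section~\ref{sec:main} states the adaptive loop (Algorithm~\ref{algorithm}) and proves~\eqref{eq:intro} (Theorem~\ref{thm:main}).

\medskip
{\bf General notation.}\quad Generic constants $C$, including generic exponents and the constants hidden in $\lesssim$, depend only on the initial mesh $\TT_0$, on $\alpha$ and $\beta$, and on $\Cdata$ from~(D1) below. We write $m^{o(1)}$ for a quantity which is bounded by $C(s)\,m^s$ for every $s>0$. By $(\cdot,\cdot)$ and $\|\cdot\|$ we denote the scalar product and norm of $L^2(\Omega)$. Derivatives of piecewise smooth functions are taken piecewise. Polynomials may be vector- or matrix-valued.

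\section{Discretization and cost model}\label{sec:discretization}

\subsection{Mesh-refinement}
Let $\TT_0$ be a conforming triangulation of $\Omega$ whose reference edges satisfy the matching condition of~\cite{bdd}. Let $\K$ be the binary forest of all triangles generated from $\TT_0$ by newest vertex bisection. These triangles are uniformly shape regular. Each edge is halved after at most two bisections, so every dyadic subsegment of an edge of $T\in\K$ is an edge of a descendant of $T$.

A \emph{partition} $\TT$ is a finite set of triangles from $\K$ with disjoint interiors which covers $\overline\Omega$. The set of its elements and their ancestors is $\tree(\TT)$. It has at most $2\#\TT$ members and depth at most $\#\TT$. For conforming $\TT$, let $\XX(\TT)\subset H^1_0(\Omega)$ be the space of continuous piecewise affine functions. We use three known facts.
\begin{itemize}
\item[\bf(R1)] {\bf Closure}~\cite{bdd}: The coarsest conforming refinement of a partition $\TT$ has $\OO(\#\TT)$ elements and is computed with $\OO(\#\TT)$ operations.
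\item[\bf(R2)] {\bf Preconditioning}~\cite{cnx}: For conforming $\TT$, there is a scalar product on $\XX(\TT)$ which is uniformly equivalent to $(\nabla\cdot,\nabla\cdot)$ and whose Riesz map is inverted with $\OO(\#\TT)$ operations.
\item[\bf(R3)] {\bf Localization}~\cite{veeser}: For conforming $\TT$, $v\in H^1_0(\Omega)$, and every (possibly discontinuous) piecewise affine $y$, it holds that $\min_{v_h\in\XX(\TT)}\|\nabla(v-v_h)\|\lesssim\|\nabla(v-y)\|$.
\end{itemize}

\subsection{Total error}
An \emph{$hp$-partition} $\DD$ is a partition together with degrees $p_T\ge1$. Its size is $|\DD|:=\sum_{T\in\DD}p_T^2$. This is equivalent to the dimension of the space $\PP(\DD)$ of all functions whose restriction to each $T$ is in $\PP_{p_T}$, the polynomials of total degree at most $p_T$. Let $h_T:=|T|^{1/2}$ and let $\Pi_{T,p}$ be the $L^2(T)$-projection onto $\PP_p$. Define
\begin{align*}
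 \osc(T,p)^2&:=\frac{h_T^2}{p^2}\norm{f-\Pi_{T,p}f}{L^2(T)}^2+\norm{g-\Pi_{T,p}g}{L^2(T)}^2,\\
 a(T,p)&:=\min_{B\in\PP_p}\norm{A-B}{L^\infty(T)}.
\end{align*}
Neither quantity increases if $p$ is raised or if $T$ is replaced by a descendant. With $\osc(\DD)^2:=\sum_{T\in\DD}\osc(T,p_T)^2$, the total error and the optimal size are
\begin{align*}
 \EE(\DD)^2&:=\min_{v\in\PP(\DD)}\norm{u-v}{H^1(\DD)}^2+\osc(\DD)^2+\max_{T\in\DD}a(T,p_T)^2,\\
 N(\eps)&:=\min\big\{|\DD|:\EE(\DD)\le\eps\big\}.
\end{align*}

\subsection{Cost model}
We count exact operations on real numbers (field operations, square roots, comparisons) and pointer operations. For the data, we suppose the following.
\begin{itemize}
\item[\bf(D1)] {\bf Access:} Given $T\in\K$ and $p\ge1$, a routine returns $\Pi_{T,p}f$, $\Pi_{T,p}g$, $\osc(T,p)$, a symmetric $A_{T,p}\in\PP_p$, and a number $\widetilde a(T,p)$ with
$$\norm{A-A_{T,p}}{L^\infty(T)}\le\widetilde a(T,p)\le\Cdata\,a(T,p).$$
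One call is charged $p^{2+o(1)}$ operations, which is essentially the length of its output.
\item[\bf(D2)] {\bf Normalization:} It holds that $\norm{u}{H^1(\Omega)}\le1$ and $N(\eps)<\infty$ for all $\eps>0$.
\end{itemize}
The first part of~(D2) is achieved by scaling $f$ and $g$. The second holds, e.g., if $A$ is uniformly continuous in the interior of each element of some partition. The routine~(D1) concerns the given data only, and all work on discrete functions is counted. As in~\cite{bdd,cnsv1}, the algorithm uses upper bounds for the generic constants.

\section{Polynomials on bisection trees}\label{sec:polynomials}

A \emph{cell} $S$ is a triangle from $\K$ or an edge of such a triangle. For an edge, $h_S$ is its length and its children are its two halves. Partitions and $hp$-partitions of a cell are defined as above, with the same formula for the size. We use the scaled norm
$$\norm{v}{S}^2:=\frac{h_S^2}{|S|}\int_S|v|^2,$$
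which is the $L^2$-norm if $S$ is a triangle. It does not increase when passing to a descendant. For $P\in\PP_p$, Markov's inequality gives
\begin{align}\label{eq:markov}
\begin{split}
 &h_S\norm{\nabla P}{L^\infty(S)}\lesssim p^2\norm{P}{L^\infty(S)},\qquad
 \norm{P}{S}\le h_S\norm{P}{L^\infty(S)}\lesssim p^2\norm{P}{S},\\
 &\big|\{x\in S:|P(x)|\ge\tfrac12\norm{P}{L^\infty(S)}\}\big|\gtrsim p^{-4}|S|.
\end{split}
\end{align}
Throughout this section, $M\ge2$ is an integer.

\subsection{Fast arithmetic}
For univariate polynomials, multiplication, Taylor shift, multipoint evaluation, and interpolation have linear cost up to logarithms~\cite{gg}. The same holds for conversion between monomials and any family of orthogonal polynomials~\cite{bss}. Moreover, the transpose of a linear map can be applied at essentially the cost of the map itself~\cite[Theorem~13.20]{bcs}.

It follows that, for polynomials of degree $p$ on a cell, products, derivatives, restrictions to descendants and edges, projections, and norms cost $\OO(p^2\log^C(2p))$ operations. Indeed, bivariate products reduce to univariate ones. An affine substitution is composed of scalings, swaps, translations, and shears, and a shear is a Taylor shift of each homogeneous component. On the reference triangle $\widehat T:=\{0\le x\le y\le1\}$, put $x=sy$. Then $x^iy^j=s^iy^{i+j}$, and an orthonormal basis is given by
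$$L_i(s)\,y^iL^{(i)}_j(y),\qquad i+j\le p,$$
where $L_i$ and $L_j^{(i)}$ are orthonormal on $[0,1]$ for the weights $1$ and $y^{2i+1}$. Conversion to and from this basis thus consists of $\OO(p)$ univariate conversions.

At the same cost, we obtain $\Pi_{\widehat T,p}I$ for any polynomial $I(s,y)$ of degree $p$ in each variable. Its moments result from a Kronecker product of two Hankel matrices, and it remains to apply the transposed conversion.

\subsection{Local approximation}
Let $S$ be a descendant of a cell $R$, where $S=R$ is allowed. Let $t:=h_S/h_R$, and let $\sigma$ be the minimum over $S$ of the barycentric coordinates of $R$. Define
$$\rho(S,R):=t/(t+\sigma)^{1/2}.$$
This number does not increase if $S$ is replaced by a descendant.

\begin{lemma}\label{lemma:local}
The descendants $S$ which lie $i$ generations below $R$ satisfy
\begin{align}\label{eq:count}
 \rho(S,R)^2\le2^{-i/2}\quad\text{and}\quad\sum_S\rho(S,R)^2\lesssim i+1.
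\end{align}
Moreover, for $P\in\PP_p$, $r\in\N$, and $\rho=\rho(S,R)$, it holds that
\begin{align}\label{eq:local}
 2^r\min_{Q\in\PP_r}\norm{P-Q}{L^\infty(S)}+h_S\norm{\nabla P}{L^\infty(S)}\lesssim\exp(C\rho p)\,\norm{P}{L^\infty(R)}.
\end{align}
\end{lemma}

\begin{proof}
Note that $\rho^2\le t\le2^{-i/2}$. For edges, this also bounds the sum by $1$. Let $\lambda_j$ be the barycentric coordinates of $R$. For triangles, $t^2=|S|/|R|$ and $\min_j\lambda_j\le\sigma+Ct$ on $S$. Hence,
$$\sum_S\rho^2\lesssim\frac1{|R|}\int_R\frac{dx}{t+\min_j\lambda_j(x)}\lesssim1+\log(1/t).$$

For~\eqref{eq:local}, we use the extremal function of the simplex~\cite{baran},~\cite[Section~5.4]{klimek}. It gives, for all complex points $z$,
$$|P(z)|\le\exp\Big(p\,\arcosh\sum_j|\lambda_j(z)|\Big)\norm{P}{L^\infty(R)}.$$
Let $z=x+\zeta\xi$ with $x\in S$, a real vector $|\xi|\le\diam S$, and a complex number $|\zeta|\le2$. Then $\lambda_j(z)=b+w$ with $b\ge\sigma$ and $|w|\lesssim t$, and
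$$|b+w|-\operatorname{Re}(b+w)\le\min\{2|w|,\,|w|^2/(2b)\}\lesssim\rho^2.$$
Since $\sum_j\lambda_j(z)=1$ and $\arcosh(1+b')\le\sqrt{2b'}$, we get $|P(z)|\le\exp(C\rho p)\norm{P}{L^\infty(R)}$. Cauchy's estimates in $\zeta$ bound $\nabla P(x)\cdot\xi$ as well as the Taylor remainder of $P$ at $x$. This yields~\eqref{eq:local}.
\end{proof}

Let $\GG(R,p)$ be the partition of $R$ obtained by bisecting cells $S$ as long as $\rho(S,R)\,p>1$. By~\eqref{eq:count}, its depth is at most $4\log_2p+1$, and
\begin{align}\label{eq:graded}
 \#\GG(R,p)\lesssim p^2\log^2(2p).
\end{align}
The next lemma is a version of the downward and upward passes of the fast multipole method~\cite{gr}.

\begin{lemma}\label{lemma:transfer}
Let $p\le M$, and let $\TT$ be a partition of a cell $R$ with $\#\TT\le M$. There is a linear map $J$ from $\PP_p$ to the piecewise polynomials on $\TT$ of degrees $r(S)\lesssim\rho(S,R)\,p+\log M$ which does not increase the $L^2(R)$-norm and satisfies
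\begin{align}\label{eq:transfer}
 \Big(\sum_{S\in\TT}\norm{P-JP}{S}^2\Big)^{1/2}\le M^{-1}\norm{P}{R}.
\end{align}
The map $J$ and its $L^2$-adjoint $J^*$ are applied with $\OO((p^2+\#\TT)\log^CM)$ operations. If $R$ is a triangle, then $\norm{\Pi_{R,p}H-J^*H}{R}\le M^{-1}\norm{H}{R}$ for all $H\in L^2(R)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:markov} and~\eqref{eq:local}, the choice $r(S):=\lceil C(\rho(S,R)p+\log M)\rceil$ ensures
$$\norm{P-\Pi_{S,r(S)}P}{S}\le M^{-3}\norm{P}{R}.$$
Start with $P$ on $R$ and descend through $\tree(\TT)$. On each cell $S$, apply $\Pi_{S,r(S)}$ to the polynomial of its parent. Let $JP$ be the result on the leaves. Each generation adds at most $M^{-3}\norm{P}{R}$ to the error. Depth and number of leaves are at most $M$, which proves~\eqref{eq:transfer}. The last claim is the adjoint estimate. Finally,~\eqref{eq:count} shows that
$$\sum_{S\in\tree(\TT)}\rho(S,R)^2\lesssim\sum_{i\ge0}\min\{i+1,\,2^{-i/2}M\}\lesssim\log^2M.$$
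Hence $\sum_Sr(S)^2\lesssim(p^2+\#\TT)\log^2M$, which bounds the cost of $J$ and, by transposition, of $J^*$.
\end{proof}

If $\TT$ refines $\GG(R,p)$, then all degrees of $JP$ are $\OO(\log M)$. The cost stated for $J^*$ refers to inputs which have already been projected to the degrees $r(S)$.

\subsection{Adaptive truncation}\label{sec:truncation}
Lemma~\ref{lemma:transfer} only provides \emph{relative} accuracy $M^{-1}$. We now prescribe an \emph{absolute} tolerance $\tau>0$. Let $P\in\PP_q$ be given on a cell $R$, and let $k:=\lceil(\log_2M)^{1/2}\rceil$. The descendants which lie a multiple of $k$ generations below $R$ are called \emph{checkpoints}. Put $R^\uparrow:=R$, $P_R:=P$, and $d(R):=q$. For a descendant $S\ne R$, let $S^\uparrow$ be the smallest checkpoint which strictly contains $S$, and define
\begin{align*}
 d(S):=\min\big\{d\ge1:\norm{P_{S^\uparrow}-\Pi_{S,d}P_{S^\uparrow}}{S}\le\tau\big\},\qquad
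 P_S:=\Pi_{S,d(S)}P_{S^\uparrow}.
\end{align*}
Given $P_{S^\uparrow}$, this costs $d(S^\uparrow)^2$ operations up to logarithms. Since $d(S)\le d(S^\uparrow)$, the number $d(S^\uparrow)$ does not increase along the tree. If $S$ lies $i$ generations below $R$, then
\begin{align}\label{eq:drift}
 \norm{P-P_S}{S}\le i\,\tau.
\end{align}
The following estimate is the core of our analysis. It does not involve the ratio $\norm{P}{R}/\tau$.

\begin{proposition}\label{prop:key}
Let $\DD$ be an $hp$-partition of $R$, and let $q\le M$ and $|\DD|\le M$. Suppose that some $V\in\PP(\DD)$ satisfies $\norm{P-V}{K}\le M\tau$ for all $K\in\DD$. Then,
\begin{align}\label{eq:key}
 \sum_{S\in\tree(\DD)}d(S^\uparrow)^2\le\Lambda(M)\,\big(q^2+|\DD|\big),\quad\text{where}\quad\Lambda(M):=(2k)^{Ck}=M^{o(1)}.
\end{align}
\end{proposition}

\begin{proof}
The proof has three steps.

\step1 Let $L:=\lceil5\log_2M\rceil+C$. For $S\in\tree(\DD)$, call $K\in\DD$ \emph{visible} from $S$ if $K\subseteq S$ lies at most $L$ generations below $S$. The other elements in $S$ have total measure at most $M2^{-L}|S|$. By~\eqref{eq:markov}, every polynomial of degree at most $M$ therefore attains half of its maximum modulus over $S$ on a visible element. Let $\mu(S)$ be the largest degree $p_K$ of a visible element. Each $K$ is visible from at most $L+1$ cells, so that
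\begin{align}\label{eq:mu}
 \sum_{S\in\tree(\DD)}\mu(S)^2\lesssim|\DD|\log M.
\end{align}
Fix $S$ and write $\mu=\mu(S)$. For visible $K$, the assumption and~\eqref{eq:drift} give $\norm{P_S-V}{K}\le2M\tau$. Every derivative $\partial^\nu$ of order $\mu+1$ annihilates $V|_K$. With~\eqref{eq:markov} and $h_S/h_K\le2^L$, we see that
$$h_S^{\mu+2}\norm{\partial^\nu P_S}{L^\infty(K)}\le M^{C\mu}\tau.$$
By the above, this bound extends from the visible elements to $S$. Taylor's theorem yields
\begin{align}\label{eq:split}
 P_S=Q+Z\quad\text{with}\quad Q\in\PP_{\mu(S)},\quad Z\in\PP_{d(S)},\quad h_S\norm{Z}{L^\infty(S)}\le M^{C\mu(S)}\tau.
\end{align}

\step2 Let $S\neq R$ be a checkpoint in $\tree(\DD)$. We use~\eqref{eq:split} for $S^\uparrow$ and approximate $Z$ on $S$ by~\eqref{eq:local}. The error in $\norm{\cdot}{S}$ is at most $\tau$ once the degree exceeds $C\rho(S,S^\uparrow)d(S^\uparrow)+C\mu(S^\uparrow)\log M$. Minimality of $d(S)$ thus proves
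\begin{align}\label{eq:recursion}
 d(S)^2\le\kappa(S)\,d(S^\uparrow)^2+X(S),
\end{align}
where $\kappa(S):=C\rho(S,S^\uparrow)^2$ and $X(S):=C\mu(S^\uparrow)^2\log^2M$. Put $X(R):=q^2$. Each checkpoint equals $S^\uparrow$ for at most $2^{k+1}$ cells $S$. Hence~\eqref{eq:mu} gives
$$\sum_SX(S)\lesssim q^2+2^k|\DD|\log^3M.$$

\step3 Iterating~\eqref{eq:recursion}, we obtain $d(S)^2\le\sum_{S'\supseteq S}W(S,S')X(S')$. Here, $S'$ runs over checkpoints, and $W(S,S')$ is the product of $\kappa(S'')$ over the checkpoints $S\subseteq S''\subsetneq S'$. Fix $S'$. By~\eqref{eq:count}, the checkpoints $S$ which lie $ik$ generations below $S'$ satisfy
$$\sum_SW(S,S')\le(Ck)^i\quad\text{and}\quad W(S,S')\le(C2^{-k/2})^i.$$
We may assume that $C2^{-k/2}\le2^{-k/4}$, since otherwise $M$ is bounded and~\eqref{eq:key} is trivial. For $i\ge4k$, we then have $W(S,S')\le2^{-k^2}\le M^{-1}$. The tree has at most $2M$ cells. Altogether,
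$$\sum_{S\in\tree(\DD)}W(S,S')\le4k(Ck)^{4k}+2.$$
We multiply by $X(S')$ and sum over $S'$ to bound the sum of $d(S)^2$ over all checkpoints. A further factor $2^{k+1}$ accounts for the remaining cells. With $\log M\le k^2$, this gives~\eqref{eq:key}.
\end{proof}

\subsection{A rough polynomial fit}
We also need the opposite direction, from many small triangles to a large one. Here, it will be enough to miss the best approximation error by a power of $M$.

\begin{lemma}\label{lemma:fit}
Let $\DD$ be an $hp$-partition of $T\in\K$, $V\in\PP(\DD)$, $p\le M$, and $|\DD|\le M$. With $\OO((p^2+|\DD|)\log^CM)$ operations, one can compute $Q\in\PP_p$ such that
$$\norm{V-Q}{T}\le M^C\norm{V-\Pi_{T,p}V}{T}.$$
\end{lemma}

\begin{proof}
We may assume that $T=\widehat T$, and we use the coordinates $(s,y)\in[0,1]^2$.

\step1 The Chebyshev nodes $s_0,\dots,s_p\in(0,1)$ have distance $\gtrsim p^{-2}$ from each other and from the endpoints, and their Lebesgue constant is $\OO(p)$. By Markov's inequality, this persists if each node is moved by $\OO(M^{-C_1})$, for a large constant $C_1$. In particular, approximate nodes suffice. Call $K\in\DD$ \emph{small} if $\diam K<\theta:=M^{-C_1-1}$, and \emph{large} otherwise. The $y$-range of a small element contains at most one of the numbers $s_j+i\theta$ with $0\le j\le p$ and $0\le i\le M$. For each $j$, we can thus choose among them a number $y_j$ which avoids the $y$-ranges of all small elements. Binary search and sorting find these with $\OO((p+\#\DD)\log M)$ operations.

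All grid points $(s_i,y_j)$ lie in large elements. Let $I(s,y)$ be the tensor-product interpolant of $V$, where each value is taken from any element containing the point. Put $Q:=\Pi_{T,p}I$ and $Q^\star:=\Pi_{T,p}V$. By~\eqref{eq:markov}, it holds that $|V-Q^\star|\le M^C\norm{V-Q^\star}{T}$ on large elements. Since the interpolation reproduces $Q^\star$, we get
$$\norm{Q-Q^\star}{T}\le\norm{I-Q^\star}{T}\le M^C\norm{V-Q^\star}{T}.$$

\step2 It remains to evaluate $V$ on the grid. Enclose each large $K$ in an $(s,y)$-rectangle whose image in $T$ has diameter $\lesssim\diam K$. If $\max_Ky\le2\diam K$, take the full $s$-range. Otherwise, take the smallest rectangle and note that $|\nabla s|\lesssim1/\max_Ky$ on $K$. Each point lies in $\OO(1)$ rectangles per generation, and large elements belong to $\OO(\log M)$ generations. Hence, the rectangles contain $\OO(p^2\log M)$ grid points in total. On an $n_1\times n_2$ subgrid with $n_1\le n_2$, we evaluate $V|_K$ first in the direction with $n_1$ points. Up to logarithms, this costs
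$$p_K(p_K+n_1)+n_1(p_K+n_2)\lesssim p_K^2+n_1n_2.$$
Summation over $K$ proves the cost bound.
\end{proof}

\section{Near-best coarsening}\label{sec:coarsening}

Let $U:=(u,\nabla u)$. This section deals with the following input: numbers $\eps>0$, $0<\delta\le1$, and $n\in\N$, and an $\R^3$-valued function $G=G_1+G_2$ with
\begin{align}\label{eq:input}
 \|U-G\|\le\eps\quad\text{and}\quad\|G_2\|\le C_0\,\eps.
\end{align}
Here, $G_1\in\PP(\DD_{\rm old})$, and $G_2$ is piecewise affine on a partition $\TT_{\rm fine}$. The summands are stored separately. We treat $C_0$ as a generic constant and set
$$m:=\max\{2,\,n,\,|\DD_{\rm old}|+\#\TT_{\rm fine}\}.$$

\begin{proposition}\label{prop:coarsen}
Suppose~{\rm(D1)} and~\eqref{eq:input}. Then Algorithm~\ref{alg:search} below stops after $m^{1+o(1)}$ operations. It either reports failure or returns an $hp$-partition $\DD$ and $Q\in\PP(\DD)$ with
\begin{align}\label{eq:coarsen}
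 |\DD|\le111\,n,\quad\|G-Q\|\le85\,\eps,\quad\osc(\DD)\le11\,\delta\eps,\quad\max_{T\in\DD}\widetilde a(T,p_T)\le\Cdata\,\delta\eps.
\end{align}
It does not fail if $n\ge N(\delta\eps)$.
\end{proposition}

\subsection{A local test}
With a large integer constant $c$, define
$$M:=m^c,\qquad\tau:=\eps M^{-1/2},\qquad\lambda:=\eps^2/n,\qquad\Theta:=\Lambda(M)\,m/n.$$
Generic exponents $C$ will not depend on $c$. We can therefore fix $c$ such that each of the finitely many terms of the form $m^CM^{-1/2}\eps$ below is at most $\sqrt\lambda$.

On each $K\in\DD_{\rm old}$, apply Section~\ref{sec:truncation} to $G_1|_K$ with $q=p_K$. This defines $P_T$ and $d(T)$ for all $T\in\K$ which are contained in an old element. They are only computed when needed. Put
$$\load(T):=\#\{K\in\TT_{\rm fine}:K\subseteq T\}+
\begin{cases}d(T^\uparrow)^2&\text{if $T$ is contained in an old element,}\\
\sum_{K\in\DD_{\rm old},\,K\subset T}p_K^2&\text{otherwise.}\end{cases}$$
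We call $(T,p)$ \emph{good} if
\begin{align}\label{eq:good}
 \norm{G-\Pi_{T,p}G}{T}^2+\delta^{-2}\osc(T,p)^2\le\lambda p^2,\qquad a(T,p)\le\delta\eps,\qquad\load(T)\le\Theta p^2.
\end{align}
If $(T,p)$ is good, then so is $(S,p)$ for every descendant $S$ of $T$.

\begin{lemma}\label{lemma:test}
Let $p^2\le111n$, and let $T\in\K$ be of generation at most $111n$. Suppose that $P_T$ is known if $T$ is contained in an old element. There is a test of cost $\Theta p^2m^{o(1)}$ which is positive whenever $(T,p)$ is good. Every positive test provides $Q\in\PP_p$ and guarantees
\begin{align}\label{eq:positive}
 \norm{G-Q}{T}\le8p\sqrt\lambda,\qquad\osc(T,p)\le\delta p\sqrt\lambda,\qquad\widetilde a(T,p)\le\Cdata\,\delta\eps.
\end{align}
\end{lemma}

\begin{proof}
The test is negative if $\load(T)>\Theta p^2$ or if one of the last two bounds in~\eqref{eq:positive} fails. Otherwise, it proceeds in three steps.

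\step1 If $T$ is contained in an old element, let $V:=P_T$, and let $\DD_T$ consist of $T$ with degree $d(T)$. Otherwise, let $V:=G_1|_T$ and $\DD_T:=\DD_{\rm old}|_T$. In both cases, $|\DD_T|\le\min\{m,\Theta p^2\}$, and~\eqref{eq:drift} gives $\norm{G_1-V}{T}\le\sqrt\lambda$. Compute $Q_0\in\PP_p$ from $V$ by Lemma~\ref{lemma:fit}, with $11m$ in place of $M$. If $(T,p)$ is good, then $V$ has distance at most $(12+C_0)\eps$ from $\PP_p$. Hence, with a constant $C_2$ independent of $c$,
\begin{align}\label{eq:rough}
 \norm{V-Q_0}{T}\le m^{C_2}\eps\le M\tau.
\end{align}

\step2 Apply the adaptive truncation to $Q_0$ along $\tree(\DD_T)$. The test is negative as soon as the running sum in~\eqref{eq:key} would exceed $\Lambda(M)(p^2+|\DD_T|)$. Otherwise, we get a piecewise polynomial $\widetilde Q_0$ on the elements of $\DD_T$ with $\norm{Q_0-\widetilde Q_0}{T}\le m^{3/2}\tau$. Put $D:=V-\widetilde Q_0$. The test is also negative if $\norm{D}{T}>2m^{C_2}\eps$. By~\eqref{eq:rough} and Proposition~\ref{prop:key}, neither happens for a good pair.

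\step3 The degrees $q_K\le11m$ of $D$ satisfy $\sum_{K\in\DD_T}q_K^2\le\Theta p^2m^{o(1)}$. Let $\TT$ be the common refinement of all $\GG(K,q_K)$ and of $\TT_{\rm fine}$ on $T$. By~\eqref{eq:graded} and the bound on $\load(T)$, it holds that $\#\TT\le\Theta p^2m^{o(1)}$ and also $\#\TT\le m^C\le M$. Apply Lemma~\ref{lemma:transfer} to $D$ on each $K$, and add $G_2$. The result $H$ is piecewise of degree $\OO(\log M)$ on $\TT$, with
$$\norm{G-Q_0-H}{T}\le\sqrt\lambda+m^{3/2}\tau+M^{-1}\norm{D}{T}\le2\sqrt\lambda
\quad\text{and}\quad M^{-1}\norm{H}{T}\le\sqrt\lambda.$$
Now let $J$ be the map of Lemma~\ref{lemma:transfer} for $T$, $p$, and $\TT$. Compute $Q_1:=J^*H$ and $\vartheta:=\norm{H-JQ_1}{T}$. Both $\norm{Q_1-\Pi_{T,p}H}{T}$ and $\norm{Q_1-JQ_1}{T}$ are at most $\sqrt\lambda$. The test is positive, with $Q:=Q_0+Q_1$, if and only if $\vartheta\le5p\sqrt\lambda$. In this case,
$$\norm{G-Q}{T}\le\vartheta+3\sqrt\lambda\le8p\sqrt\lambda.$$
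For a good pair, we indeed have $\vartheta\le\norm{G-\Pi_{T,p}G}{T}+4\sqrt\lambda\le5p\sqrt\lambda$. Each of the steps respects the stated cost.
\end{proof}

\subsection{Tree search}
We traverse $\K$ depth-first. The \emph{stack} consists of the currently visited triangle and its ancestors. A triangle is \emph{finished} if it has been accepted or if both of its children are finished. No further descendant of a finished triangle is visited. A clock $t$ decides which degrees are tried; its schedule is similar to the universal restart sequence of~\cite{lsz}. Let $\omega(S):=\lceil d(S^\uparrow)^2/\Theta\rceil$ if $S$ is contained in an old element, and $\omega(S):=1$ otherwise.

\begin{algorithm}\label{alg:search}
\textsc{Input:} $G_1$, $G_2$, $\eps$, $\delta$, $n$. Set $t:=0$.\\
\textsc{Loop:} Until all triangles of $\TT_0$ are finished, visit the next triangle $S$ as follows.
\begin{itemize}
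\item[\rm(i)] If $t+\omega(S)>111n$, report failure. Otherwise, set $t(S):=t$ and $t:=t+\omega(S)$. Compute $P_S$ if $S$ is contained in an old element.
\item[\rm(ii)] For each $p\in\{1,2,4,\dots\}$ such that $(t(S),t]$ contains a multiple of $p^2$, test $(S,p)$. If the test is positive, find by binary search on the stack a triangle $T$ with positive test which is in $\TT_0$ or whose parent has a negative test. Call $(T,p)$ a candidate if $t-t(T)\ge p^2$.
\item[\rm(iii)] If there are candidates, accept one with the largest triangle $T$, and discard all previously accepted descendants of $T$.
\end{itemize}
\textsc{Output:} The accepted pairs $\DD$ and the polynomials $Q$ from their tests.\qed
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:coarsen}]
We treat cost and accuracy first, and success afterwards.

\step1 The clock never exceeds $111n$. Each $p$ is thus treated in at most $111n/p^2$ visits, with $\OO(\log m)$ tests each. Computing $P_S$ costs $\Theta\,\omega(S)\,m^{o(1)}$. The total cost is $n\Theta m^{o(1)}=m^{1+o(1)}$.

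If the algorithm does not fail, the accepted triangles form a partition. They were on the stack during disjoint time intervals of length at least $p_T^2$. Hence $|\DD|\le111n$, and summation of~\eqref{eq:positive} gives~\eqref{eq:coarsen}.

\step2 Let $\DD^\star$ satisfy $|\DD^\star|\le n$ and $\EE(\DD^\star)\le\delta\eps$. By~\eqref{eq:input}, the $L^2$-projection $V$ of $G$ onto $\PP(\DD^\star)$ satisfies $\|G-V\|\le2\eps$. Thus, $\|G_1-V\|\le(2+C_0)\eps\le M\tau$. We apply Proposition~\ref{prop:key} to each old element which belongs to $\tree(\DD^\star)$. Summing over all $S\in\tree(\DD^\star)$ which are contained in old elements, we get
\begin{align}\label{eq:charge}
 \sum_Sd(S^\uparrow)^2\le\Lambda(M)(m+n)\le2\Theta n.
\end{align}
In particular, $\sum_{T\in\DD^\star}\load(T)\le m+2\Theta n\le3\Theta n$. For $T\in\DD^\star$ with degree $p_T$, put
$$e_T:=\norm{G-V}{T}^2+\delta^{-2}\osc(T,p_T)^2,$$
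so that $\sum_Te_T\le5\lambda n$. Let $\bar p_T$ be the smallest power of two with
$$\bar p_T^2\ge\max\{p_T^2,\,e_T/\lambda,\,\load(T)/\Theta\}.$$
Then $(T,\bar p_T)$ is good, and $\sum_T\bar p_T^2\le4(n+5n+3n)=36n$.

\step3 Fix $T\in\DD^\star$ and $p=\bar p_T$. We claim that the visits to $T$ and its descendants advance the clock by less than $3p^2$. Each of them has $\omega(S)\le p^2$, because $\load(S)\le\Theta p^2$. Let $t^\circ$ be the first multiple of $p^2$ with $t^\circ\ge t(T)+p^2$. Consider the visit inside $T$, if any, in which the clock reaches or passes $t^\circ$. All triangles on the stack which are contained in $T$ are good for $p$. The binary search therefore returns $T$ or an ancestor of $T$, and this is a candidate. So $T$ leaves the stack at a time $t<t^\circ+p^2<t(T)+3p^2$, which proves the claim.

All other visited triangles are non-leaves of $\tree(\DD^\star)$. By~\eqref{eq:charge}, their weights sum to at most $n+2n$. Hence $t+\omega(S)\le3n+3\cdot36n=111n$ in every visit, and the algorithm does not fail.
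\end{proof}

\subsection{Recovery of a potential}
The last two components of $Q$ need not form a gradient. This is repaired elementwise.

\begin{lemma}\label{lemma:potential}
Let $T\in\K$ and $Q=(Q^0,Q')\in\PP_p\times\PP_p^2$. With $\OO(p^2\log^C(2p))$ operations, one can compute $w\in\PP_{p+1}$ such that $\norm{u-w}{H^1(T)}\lesssim\norm{U-Q}{T}$.
\end{lemma}

\begin{proof}
Let $\psi$ be smooth with integral $1$ and support in a ball inside $\widehat T$. By~\cite{cm}, the operator
$$\RR\sigma(x):=\int\psi(z)\,(x-z)\cdot\int_0^1\sigma\big(tx+(1-t)z\big)\,dt\,dz$$
is bounded from $L^2(\widehat T)^2$ to $H^1(\widehat T)$, maps $\PP_p^2$ to $\PP_{p+1}$, and satisfies $\nabla\RR\nabla v=\nabla v$. We transfer it to $T$ by the covariant affine transformation. Let $w$ be $\RR Q'$ plus a constant such that $w$ and $Q^0$ have the same mean. Then $\nabla(u-w)=\nabla\RR(\nabla u-Q')$, and the Poincar\'e inequality gives the estimate.

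To compute $\RR Q'$, note that for $\chi\in\{\psi,z_1\psi,z_2\psi\}$ and each multi-index $\nu$,
$$\int\chi(z)\int_0^1\big(tx+(1-t)z\big)^\nu dt\,dz=\frac{\nu!}{(|\nu|+1)!}\sum_{\nu'+\nu''=\nu}\frac{|\nu'|!}{\nu'!}\,x^{\nu'}\,\frac{|\nu''|!}{\nu''!}\int\chi(z)z^{\nu''}dz.$$
On the coefficients, this amounts to two diagonal scalings and one bivariate convolution. For $\psi$, take a rescaled tensor product of the smooth density of $\sum_{i\ge1}2^{-i}\xi_i$, with independent $\xi_i$ uniform on $[0,1]$. By self-similarity, its moments obey a triangular recursion and cost $\OO(p^2)$ operations.
\end{proof}

\section{Error reduction}\label{sec:reduction}

Let $\DD$ be an $hp$-partition with $|\DD|\le m$, where $m\ge2$. Let $w,\widetilde f,\widetilde g,\widetilde A\in\PP(\DD)$, where $\widetilde A$ is symmetric with eigenvalues in $[\alpha/2,2\beta]$. Let $\widetilde u\in H^1_0(\Omega)$ solve~\eqref{eq:pde} for these data.

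\begin{proposition}\label{prop:reduce}
Fix $0<\kappa<1$. Suppose that a number $\teps>0$ with $\|\nabla(\widetilde u-w)\|\le\teps$ is given. With $m^{1+o(1)}$ operations, one can compute a conforming refinement $\TT$ of $\DD$ and a (discontinuous) piecewise affine function $y$ on $\TT$ such that
$$\norm{\widetilde u-w-y}{H^1(\TT)}\le\kappa\,\teps.$$
The cost bound depends on $\kappa$, but not on $\teps$.
\end{proposition}

\subsection{Residuals}
Suppose that edges of two elements of $\DD$ overlap. Then both are dyadic subsegments of an edge of $\TT_0$ or of the segment which bisects the smallest common ancestor. So one contains the other. An edge of an element is called a \emph{face} if it lies on $\partial\Omega$ or is contained in an edge of another element. Every other edge is split into faces, which are full edges of the neighbors. The faces can be read off from the closure~(R1).

Let $\varphi:=\widetilde A\nabla w-\widetilde g$ and $\res:=\widetilde f+\diver\varphi$ elementwise. On interior faces, let $\jmp=(\jmp_n,\jmp_t)$ consist of the jumps of the normal component of $\varphi$ and of the tangential derivative $\partial_tw$. On boundary faces, let $\jmp:=(0,\partial_tw)$. Inside the elements, put $\jmp:=0$. With suitable orientations, integration by parts shows that
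\begin{align}\label{eq:residual}
\begin{aligned}
 (\widetilde A\nabla(\widetilde u-w),\nabla v)&=(\res,v)-\sum_E\int_E\jmp_nv&&\text{for }v\in H^1_0(\Omega),\\
 (\nabla(\widetilde u-w),\curl v)&=\sum_E\int_E\jmp_tv&&\text{for }v\in H^1(\Omega).
\end{aligned}
\end{align}

\begin{lemma}\label{lemma:efficiency}
Let $q\ge1$, and consider triangles $K\in\K$ which are contained in elements of $\DD$. Let $E$ be a common edge of two such triangles on opposite sides, or a boundary edge of one, and let $\TT_E$ be the set of these triangles. Then,
\begin{align*}
 h_K\norm{\res}{K}&\lesssim q^C\big(\norm{\nabla(\widetilde u-w)}{K}+h_K\norm{\res-\Pi_{K,q}\res}{K}\big),\\
 \norm{\jmp}{E}&\lesssim q^C\Big(\norm{\jmp-\Pi_{E,q}\jmp}{E}+\sum_{K\in\TT_E}\big(\norm{\nabla(\widetilde u-w)}{K}+h_K\norm{\res}{K}\big)\Big).
\end{align*}
\end{lemma}

\begin{proof}
This is the bubble function argument of~\cite{verfuerth}. Test~\eqref{eq:residual} with the element bubble times $\Pi_{K,q}\res$, and with the edge bubble times $\Pi_{E,q}\jmp_n$ resp.\ $\Pi_{E,q}\jmp_t$. The edge polynomials are extended into $K$ constantly along another edge of $K$. By~\eqref{eq:markov}, the inverse estimates and the equivalence of bubble-weighted and unweighted norms hold with constants $\lesssim q^C$.
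\end{proof}

For a conforming refinement $\TT$ of $\DD$, we abbreviate
$$\eta(\TT;\res,\jmp)^2:=\sum_{K\in\TT}h_K^2\norm{\res}{K}^2+\sum_{E\text{ edge of }\TT}\norm{\jmp}{E}^2.$$
A uniform refinement bisects each triangle twice. It reduces this quantity at least by the factor $2^{-1/2}$, since the jump term vanishes on the new interior edges.

\subsection{Low-order correction}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Let $\gamma>0$ be a small constant to be fixed at the end. Put $M:=m^c$ and $\tau:=\teps M^{-1/2}$. The integer $c=c(\gamma)$ is chosen so large that all terms $m^CM^{-1/2}$ below are at most $\gamma$. Generic constants depend neither on $c$ nor on $\gamma$, whereas the terms $m^{o(1)}$ may. The proof has five steps.

\step1 We compress the jumps. Lemma~\ref{lemma:efficiency} with $q=2m$ gives
\begin{align}\label{eq:crude}
 h_T\norm{\res}{T}+\norm{\jmp}{E}\le m^C\teps\le M\tau\quad\text{for all $T\in\DD$ and all faces $E$}.
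\end{align}
Suppose that an edge of $T\in\DD$ is split into several faces $E$. There, $\jmp=\pm(P-V)$, where $P\in\PP_{2p_T}$ collects the traces from $T$, and $V|_E\in\PP_{2p_{T_E}}$ collects those from the neighbor $T_E$. Truncate $P$ adaptively along this edge, and set $\jmp':=\pm(P_E-V)$ on $E$. On all other faces, set $\jmp':=\jmp$. By~\eqref{eq:crude}, Proposition~\ref{prop:key} applies. Each element has three edges, so the total cost is $m^{1+o(1)}$, and the degrees $1\le q_E\le2m$ of $\jmp'$ satisfy
$$\sum_Eq_E^2\le m^{1+o(1)}.$$
Moreover,~\eqref{eq:drift} gives $\norm{\jmp-\jmp'}{E}\le m\tau$.

\step2 We pass to low degrees. Let $\TT'$ be the coarsest conforming partition which refines all $\GG(T,2p_T)$ and whose edges refine all $\GG(E,q_E)$. By~\eqref{eq:graded} and~(R1), it holds that $\#\TT'\le m^{1+o(1)}$ and also $\#\TT'\le m^C$. Apply Lemma~\ref{lemma:transfer} to $\res$ on each $T\in\DD$ and to $\jmp'$ on each face. This gives $\widehat\res$ and $\widehat\jmp$ of degree $\OO(\log M)$ on $\TT'$ with
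\begin{align}\label{eq:surrogate}
 \eta(\TT';\res-\widehat\res,\jmp-\widehat\jmp)\le m^CM^{-1/2}\teps\le\gamma\teps.
\end{align}
Lemma~\ref{lemma:efficiency} with $q\simeq\log M$ now shows that $\eta(\TT';\res,\jmp)\lesssim\teps\log^CM$.

For $v\in H^1_0(\Omega)$, the means of $v$ on a triangle and on its parent differ by $\OO(\|\nabla v\|)$. With the Poincar\'e and trace inequalities, this gives $h_S^{-1}\norm{v}{S}\lesssim\#\TT'\,\|\nabla v\|$ for all elements and edges $S$ of $\TT'$. By~\eqref{eq:residual} and the first bound in~\eqref{eq:surrogate}, the functional $\widehat F(v):=(\widehat\res,v)-\sum_E\int_E\widehat\jmp_nv$ thus satisfies
\begin{align}\label{eq:dual}
 \big|(\widetilde A\nabla(\widetilde u-w),\nabla v)-\widehat F(v)\big|\le m^CM^{-1/2}\teps\,\|\nabla v\|\le\gamma\teps\,\|\nabla v\|.
\end{align}

We also apply Lemma~\ref{lemma:transfer} to $\widetilde A$ on each $\GG(T,2p_T)$. These partitions have depth $\OO(\log m)$. By~\eqref{eq:markov}, the result $\widehat A$ satisfies $\norm{\widetilde A-\widehat A}{L^\infty(\Omega)}\le m^CM^{-1/2}\le\gamma$. Moreover,~\eqref{eq:local} gives $h_K\norm{\nabla\widetilde A}{L^\infty(K)}\lesssim1$ for $K\in\TT'$.

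Let $\TT_1$ be obtained from $\TT'$ by $\OO(\log(\gamma^{-1}\log M))$ uniform refinements. Let $A_1$ be piecewise constant on $\TT_1$, with the values of $\widehat A$ at the barycenters. Then $\#\TT_1\le m^{1+o(1)}$, and
\begin{align}\label{eq:small}
 \eta(\TT_1;\res,\jmp)+\eta(\TT_1;\widehat\res,\widehat\jmp)\lesssim\gamma\teps,\qquad\norm{\widetilde A-A_1}{L^\infty(\Omega)}\lesssim\gamma.
\end{align}
For small $\gamma$, the eigenvalues of $A_1$ lie in $[\alpha/4,3\beta]$.

\step3 We derive an equation for the correction. Let $Y$ be the set of all piecewise affine $y$ on $\TT_1$ such that $w+y$ is continuous at all vertices and vanishes at the boundary vertices. This is a translate of $\XX(\TT_1)$. On an edge $E$ of $\TT_1$, the jump of $w+y$ (its trace, if $E\subset\partial\Omega$) does not depend on $y\in Y$. It vanishes at the endpoints, and its derivative is $\jmp_t$ minus the mean of $\jmp_t$. We lift each of these jumps into one adjacent triangle, with zero trace on the other two edges. By scaling, we obtain a function $b$, which is not computed, such that
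$$w+y+b\in H^1_0(\Omega)\quad\text{for all }y\in Y,\qquad\norm{b}{H^1(\TT_1)}\lesssim\eta(\TT_1;\res,\jmp)\lesssim\gamma\teps.$$
Consequently, $\widetilde z:=\widetilde u-w-b$ belongs to $Z:=Y+H^1_0(\Omega)$, and $\|\nabla\widetilde z\|\lesssim\teps$. Apply~(R3) to $\widetilde z-y\in H^1_0(\Omega)$ for some $y\in Y$, with the piecewise affine function $-y$. This provides
\begin{align}\label{eq:ystar}
 y^\star\in Y\quad\text{with}\quad\|\nabla y^\star\|\lesssim\teps.
\end{align}
Let $z\in Z$ solve
$$(A_1\nabla z,\nabla v)=\widehat F(v)\quad\text{for all }v\in H^1_0(\Omega).$$
Since $\widetilde z-z\in H^1_0(\Omega)$, the estimates~\eqref{eq:dual}--\eqref{eq:small} and the bound on $b$ show that $\|\nabla(\widetilde z-z)\|\lesssim\gamma\teps$.

\step4 We approximate $z$. Let $\TT_{i+1}$ be the uniform refinement of $\TT_i$, and let $z_i\in Y+\XX(\TT_i)$ be the Galerkin approximation of $z$. Define
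$$\zeta_i:=\eta\big(\TT_i;\,\widehat\res,\ \widehat\jmp_n+[A_1\nabla z_i]_n\big),$$
where $[\cdot]_n$ is the normal jump across interior edges. Since $z-z_i\in H^1_0(\Omega)$, the usual residual estimate~\cite{verfuerth} gives $\|\nabla(z-z_i)\|\lesssim\zeta_i$. By~\eqref{eq:ystar} and the C\'ea lemma, $\|\nabla z_1\|\lesssim\teps$. With~\eqref{eq:small}, this yields $\zeta_1\lesssim\teps$. A discrete trace inequality gives
$$\zeta_{i+1}\le2^{-1/2}\zeta_i+C\|\nabla(z_{i+1}-z_i)\|.$$
By Galerkin orthogonality, $\sum_{j\ge i}\|\nabla(z_{j+1}-z_j)\|^2\lesssim\|\nabla(z-z_i)\|^2\lesssim\zeta_i^2$. As in~\cite{axioms}, it follows that $\sum_{j\ge i}\zeta_j^2\lesssim\zeta_i^2$, so that these tails decay geometrically. For some $i\lesssim\log(1/\gamma)$, we therefore have $\|\nabla(z-z_i)\|\le\gamma\teps$. Put $\TT:=\TT_i$. Then $\#\TT\le m^{1+o(1)}$, and the linear system for $z_i$ is assembled with $m^{1+o(1)}$ operations.

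\step5 We solve this system inexactly, for which we need a starting value of size $m^C\teps$. The conditions defining $Y$ only involve the values of $w|_T$ at vertices on $\partial T$, for $T\in\DD$. These are obtained by univariate multipoint evaluation. Take a spanning forest of the edge graph of $\TT_1$ whose roots are the boundary vertices. For each of its edges $xx'$, pick an adjacent $K\in\TT_1$ and require $y^0|_K(x')=y^0|_K(x)$. Proceeding from the roots, this determines $y^0\in Y$.

The function $y^0-y^\star\in\XX(\TT_1)$ changes along each forest edge by at most $C\norm{\nabla y^\star}{K}\lesssim\teps$. Its nodal values are thus $\lesssim\#\TT_1\,\teps$. Hence,
$$\|\nabla(z_i-y^0)\|\lesssim(\#\TT_1)^{3/2}\,\teps.$$
With respect to the scalar product from~(R2), the discrete operator is uniformly coercive and bounded. The damped Picard iteration is therefore a uniform contraction~\cite[Section~2]{ghps18}, and one step costs $\OO(\#\TT)$. After $\OO(\log(\#\TT_1/\gamma))$ steps from $y^0$, we obtain $y\in Y+\XX(\TT)$ with $\|\nabla(z_i-y)\|\le\gamma\teps$.

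Finally, $\widetilde u-w-y=b+(\widetilde z-y)$ with $\widetilde z-y\in H^1_0(\Omega)$. Steps~3--5 and the Friedrichs inequality give $\norm{\widetilde u-w-y}{H^1(\TT)}\lesssim\gamma\teps$. It remains to fix $\gamma$ as a small multiple of $\kappa$.
\end{proof}

\section{Instance optimality and computational work}\label{sec:main}

\subsection{Adaptive algorithm}
Recall that $\eps_\ell=2^{-\ell}$. Let $\Cerr$ be $86$ times the constant of Lemma~\ref{lemma:potential}.

\begin{algorithm}\label{algorithm}
\textsc{Input:} Initial triangulation $\TT_0$, parameter $0<\delta\le1$, and $G_1:=G_2:=0$ on $\TT_0$ with degree one.\\
\textsc{Adaptive loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] Run Algorithm~\ref{alg:search} with $\eps=\eps_\ell$ and $n=1,2,4,\dots$ until it returns $\DD$ and $Q$. Let $\widetilde f,\widetilde g,\widetilde A\in\PP(\DD)$ be the data approximations from~{\rm(D1)}.
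\item[\rm(ii)] Raise all degrees of $\DD$ by one to obtain $\DD_\ell$. Compute $u_\ell\in\PP(\DD_\ell)$ from $Q$ by Lemma~\ref{lemma:potential}.
\item[\rm(iii)] Compute $y$ by Proposition~\ref{prop:reduce} with $w=u_\ell$, $\teps=(\Cerr+1)\eps_\ell$, and $\kappa=1/(4\Cerr+4)$. Set $G_1:=(u_\ell,\nabla u_\ell)$ and $G_2:=(y,\nabla y)$.
\end{itemize}
\textsc{Output:} The $hp$-partitions $\DD_\ell$ and the approximations $u_\ell$.\qed
\end{algorithm}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Suppose~{\rm(D1)--(D2)}. There exists $0<\delta\le1$ such that Algorithm~\ref{algorithm} is well defined and, for all $\ell\ge0$,
\begin{align}\label{eq:main1}
 \norm{u-u_\ell}{H^1(\DD_\ell)}\le\Cerr\,\eps_\ell,\qquad\EE(\DD_\ell)\lesssim\eps_\ell,\qquad|\DD_\ell|\le888\,N(\delta\eps_\ell).
\end{align}
Moreover, for every $s>0$, the number of operations in step $\ell$ is at most
\begin{align}\label{eq:main2}
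 \Cwork\,N(\delta\eps_\ell)^{1+s}.
\end{align}
The constants $\delta$ and $\Cerr$ depend only on $\TT_0$, $\alpha$, $\beta$, and $\Cdata$. The constant $\Cwork$ depends additionally on $s$ and on the cost of~{\rm(D1)}. The algorithm does not depend on $s$.
\end{theorem}

\begin{proof}
We argue in two steps.

\step1 We show by induction that~\eqref{eq:input} holds at the beginning of step $\ell$, with $\eps=\eps_\ell$ and $C_0=2\Cerr+1$. For $\ell=0$, this is~(D2). Suppose that it holds for $\ell$. By Proposition~\ref{prop:coarsen}, part~(i) terminates with $n\le2N(\delta\eps_\ell)$, and $\|U-Q\|\le86\eps_\ell$. Together with Lemma~\ref{lemma:potential} and $|\DD_\ell|\le4\cdot111n$, this gives~\eqref{eq:main1}.

If $\Cdata\delta\le\alpha/2$, the eigenvalues of $\widetilde A$ lie in $[\alpha/2,2\beta]$. For $v\in H^1_0(\Omega)$, it holds that
$$(\widetilde A\nabla(u-\widetilde u),\nabla v)=(f-\widetilde f,v)+(g-\widetilde g,\nabla v)-((A-\widetilde A)\nabla u,\nabla v).$$
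Recall from~\cite{bs} that $\norm{v-\Pi_{T,p}v}{T}\lesssim(h_T/p)\norm{\nabla v}{T}$. With~\eqref{eq:coarsen} and~(D2), we infer that $\norm{u-\widetilde u}{H^1(\Omega)}\lesssim\delta\eps_\ell$. We fix $\delta$ such that this norm is at most $\eps_\ell/4$. Then Proposition~\ref{prop:reduce} applies in part~(iii), and the new function $G$ satisfies
$$\|U-G\|\le\eps_\ell/4+\kappa\teps=\eps_{\ell+1}\quad\text{and}\quad\|G_2\|\le\Cerr\eps_\ell+\eps_{\ell+1}=C_0\eps_{\ell+1}.$$
This closes the induction.

\step2 Let $N_\ell:=N(\delta\eps_\ell)$, which is nondecreasing in $\ell$. Since $|\DD_\ell|\lesssim N_\ell$, parts~(ii)--(iii) cost $N_\ell^{1+o(1)}$ operations. In particular, the input of part~(i) in step $\ell\ge1$ has size at most $N_{\ell-1}^{1+o(1)}\le N_\ell^{1+o(1)}$. For $\ell=0$, its size is $\OO(1)$. Part~(i) consists of $\OO(1+\log N_\ell)$ runs of Algorithm~\ref{alg:search}, each with $m\le N_\ell^{1+o(1)}$. Proposition~\ref{prop:coarsen} thus yields~\eqref{eq:main2}.
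\end{proof}

\subsection{Rates with respect to the overall work}
Let $W_\ell$ be the total number of operations in the steps $0,\dots,\ell$.

\begin{corollary}\label{cor:rates}
In the setting of Theorem~\ref{thm:main}, let $r>0$ and $C_N>0$.
\begin{itemize}
\item[\rm(a)] If $N(\eps)\le C_N\,\eps^{-1/r}$ for $0<\eps\le1$, then for each $0<r'<r$ there exists $C'>0$ with $\norm{u-u_\ell}{H^1(\DD_\ell)}\le C'\,W_\ell^{-r'}$ for all $\ell$.
\item[\rm(b)] If $N(\eps)\le C_N(1+|\log\eps|)^r$ for $0<\eps\le1$, then for each $0<r'<1/(r+1)$ there exist $C',c'>0$ with $\norm{u-u_\ell}{H^1(\DD_\ell)}\le C'\exp(-c'\,W_\ell^{r'})$ for all $\ell$.
\end{itemize}
\end{corollary}

\begin{proof}
We sum~\eqref{eq:main2} over the steps. Up to constants, $W_\ell$ is bounded by $2^{\ell(1+s)/r}$ in case~(a) and by $(\ell+1)^{1+r(1+s)}$ in case~(b). Choose $s$ small and use~\eqref{eq:main1}.
\end{proof}

In~(a), there is no upper limit on $r$, in contrast to methods of fixed degree. In~(b), the additional $1$ in the exponent $1/(r+1)$ is the number of steps, which is proportional to $|\log\eps_\ell|$.

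\section{Conclusions}

We have shown that near-best $hp$-approximations of diffusion problems on polygons can be computed at a cost per step which is almost linear in the size of the optimal $hp$-partition. The result holds for each individual problem and each accuracy. It covers variable coefficients, and it accounts for coarsening, assembly, and the iterative solver. No Galerkin system of high degree is ever solved.

The result is one of arithmetic complexity. We have not analyzed round-off errors, optimized the constants, or implemented the method. Several questions remain open. Can the factor $N^{o(1)}$ be replaced by a power of $\log N$? Can the same cost be achieved with continuous approximations, if one compares with conforming $hp$-spaces only? Does the result extend to three dimensions, where the sum in~\eqref{eq:count}, with cubes instead of squares, grows exponentially in the generation?

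\end{document}
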